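\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\textbf{The number of disjoint crossings in level sets of the planar Gaussian free field}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the set on which the discrete Gaussian free field in a planar box of size $N$ exceeds a fixed level. Ding and Li asked whether the number of disjoint crossings of a macroscopic annulus in this set is tight. We show that it is not, and that it grows at a rate strictly between polylogarithmic and polynomial. Conditionally on a crossing of a slightly wider annulus, it equals $\exp((\log N)^{1/2+o(1)})$ with high probability.

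Both bounds rest on a four-arm estimate with exponent $2$. We obtain it by counting the macroscopic saddles of the field at all levels together, and then passing to a fixed level by the approximate invariance of the field under the addition of constants.
\end{abstract}

\section{Introduction}

A crossing of an annulus in a random subset of the lattice is a path in that subset joining the two boundaries. By Menger's theorem, the largest number of disjoint crossings is also the least number of vertices whose removal destroys every crossing, so it measures how robust the connection is. For planar Bernoulli percolation in an annulus of size $N$, this number is tight at the critical point and of order $N$ above it (see \cite{Gri}).

Level sets of the planar Gaussian free field (GFF) resemble critical percolation at every fixed level, in that annulus crossing probabilities stay away from both $0$ and $1$ \cite{DL,BGL}. Their finer geometry is different. Ding and Li \cite{DL} found crossings of length $N^{1+o(1)}$, and the bound was improved to $O(N(\log N)^{1/4})$ by Ding and Wirth \cite{DW} on the metric graph and by Bi, Gao and Li \cite{BGL} on the lattice. Among the open problems in \cite[Section 1.3]{DL} is the question of whether the number of disjoint crossings is tight, as it is in critical percolation. We answer this question and find the rate of growth.

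To state the result, write $|\cdot|$ for the $\ell^\infty$ norm, $B(x,r):=\{v\in\Z^2:|v-x|\le r\}$ and $B(r):=B(0,r)$. The outermost layer of a box $B$ is denoted by $\partial B$. Let
\[
\langle f,g\rangle:=\sum_{\{u,v\}}(f(u)-f(v))(g(u)-g(v)),\qquad \|f\|^2:=\langle f,f\rangle,
\]
where the sum is over the edges of $\Z^2$. The GFF on $B$ is the random function $\phi$ that vanishes on $\partial B$ and outside $B$, with density proportional to $e^{-\|\phi\|^2/2}$. For the GFF on $B(N)$, a level $h\in\mathbb R$ and $0<\alpha<\beta<1$, let $D_N(\alpha,\beta;h)$ be the largest number of vertex-disjoint nearest-neighbour paths in $\{\phi\ge h\}$ from $\partial B(\alpha N)$ to $\partial B(\beta N)$. Counting edge-disjoint paths would change this number by a factor of at most $4$.

\begin{theorem}\label{main}
Fix $h\in\mathbb R$ and $0<\alpha'<\alpha<\beta<\beta'<1$. For every $\kappa>0$,
\begin{equation}\label{upper}
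\lim_{N\to\infty}\PP\Big(D_N(\alpha,\beta;h)\le \exp\big((\log N)^{1/2+\kappa}\big)\Big)=1 .
\end{equation}
For every $p>0$ there exists $c>0$ such that
\begin{equation}\label{lower}
\liminf_{N\to\infty}\PP\Big(D_N(\alpha,\beta;h)\ge \exp\Big(c\sqrt{\tfrac{\log N}{\log\log N}}\Big)\ \Big|\ D_N(\alpha',\beta';h)\ge1\Big)\ge 1-p .
\end{equation}
\end{theorem}

Conditioning on a crossing of a wider annulus is also the form of the results in \cite{DW,BGL}. The conditioning event has probability bounded below for every $h$, by the Cameron--Martin formula and the following estimate.

\begin{theorem}[\textbf{Ding, Li \cite[Section 2.1]{DL}}]
For $0<\alpha<\beta<1$ there exists $c>0$ such that $\PP(D_N(\alpha,\beta;h)\ge1)\ge1-2e^{-ch^2}$ for every $h<0$ and all large $N$.
\end{theorem}

Thus $D_N$ is tight at no level. Under the conditioning in \eqref{lower}, the ratio $\log\log D_N/\log\log N$ tends to $1/2$ in probability. We do not determine whether $\log D_N$ is of the exact order $\sqrt{\log N}$.

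The main input to both bounds is an arm estimate. From now on a \emph{path} has steps of $\ell^\infty$ length one, and clusters and connections refer to such paths. A nearest-neighbour path is called a \emph{lattice path}.

\begin{theorem}\label{arms}
There exist $C,c>0$ such that the following holds for $B(x,R)\subseteq B(N)$, $1\le r<R$, $t\in\mathbb R$ and $\eps\in[0,1]$. The probability that the annulus $B(x,R)\setminus B(x,r)$ has two crossings in $\{\phi<t\}$ which are not connected, within the annulus, in $\{\phi<t+\eps\}$ is at most $C(r/R)^{2+c\eps}$.
\end{theorem}

The closest earlier estimates concern clusters of the critical loop soup. Their four-arm events were studied by Gao, Nolin and Qian \cite{GNQ} and, up to constants, by Bi, Gao, Nolin and Qian \cite{BGNQ}. We need an estimate for the level sets of the discrete field, with a gain when the two levels differ. Our proof uses no scaling limit.

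The exponent $1/2$ in Theorem \ref{main} comes from a balance between levels and scales. Divide a unit range of levels into $1/\eps$ steps. A separating circuit can be rerouted around an isolated group of its high vertices at the price of one step, unless the event of Theorem \ref{arms} occurs there. The exponent $2$ exactly cancels the entropy of the positions of these groups. The extra $c\eps$ then forces their number to double, at each step, within about $1/\eps$ scales. There are about $\log N$ scales, so the best choice is $\eps\approx(\log N)^{-1/2}$.

Several tools are borrowed. Section \ref{count} uses an exploration martingale, in the spirit of \cite{DL,DW}. We condition on signs only and use entropic repulsion at the explored boundary, as Schramm and Sheffield \cite{SS} did; see also \cite{DWW}. Counting saddles through the merging of level-set components is familiar for smooth Gaussian fields \cite{BMM}. The recursion in Lemma \ref{zip} is of the type used by Gou\'er\'e \cite{Gou}, and removing isolated groups of defects in rounds is an idea of G\'acs \cite{Gac}.

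Section \ref{prelim} collects the facts about the GFF that we need. In Section \ref{saddles} we count saddles and study paths that minimize the maximum of the field. Theorem \ref{arms} is proved in Section \ref{armsec}, and Theorem \ref{main} in Section \ref{mainsec}.

\section{Preliminaries on the free field}\label{prelim}

We use the standard duality of site percolation on $\Z^2$. A set contains no lattice path across an annulus if and only if its complement contains a closed path in the annulus with non-zero winding number. The same holds with paths and lattice paths exchanged, and there is a corresponding statement for rectangles. A \emph{lattice circuit} in an annulus is a simple closed lattice path that surrounds the hole.

The constants $C,c$ may change from line to line and may depend on parameters that have been fixed. The symbol $C_0$ always stands for an absolute constant. We use the following standard facts (see \cite{Bis,BDZ} for the field and \cite{LL} for the potential theory).

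\medskip\noindent\emph{Cameron--Martin formula.} If $f$ vanishes on and outside the boundary of the box, then for every event $E$ and $\kappa\in(0,1)$,
\begin{equation}\label{CM}
\PP(\phi+f\in E)=\E\big[\one_E(\phi)e^{\langle\phi,f\rangle-\|f\|^2/2}\big]\le \PP(\phi\in E)^{1-\kappa}e^{\|f\|^2/(2\kappa)} .
\end{equation}
The laws of $\phi$ and $\phi+f$ are at total variation distance at most $\|f\|$.

\medskip\noindent\emph{Markov property.} On a box $B(x,r)\subseteq B(N)$, the GFF on $B(N)$ equals $\psi+H$. Here $H$ is the harmonic extension of its values on $\partial B(x,r)$, and $\psi$ is a GFF on $B(x,r)$ independent of the field on and outside $\partial B(x,r)$. We have $\operatorname{Var}H(x)\le C_0(1+\log(N/r))$. For fixed $\lambda<1$, the oscillation of $H$ on $B(x,\lambda r)$ has a Gaussian tail, uniformly in $x,r,N$.

\medskip\noindent\emph{Harmonic functions.} If $H$ is harmonic on $B(x,4r)$ with oscillation $\omega$, then its first and second differences on $B(x,3r)$ are $O(\omega/r)$ and $O(\omega/r^2)$. Multiplying $H-H(x)$ by a smooth cutoff gives a function $f$ supported in $B(x,3r)$ such that
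\begin{equation}\label{cutoff}
f=H-H(x)\text{ on }B(x,2r),\qquad \|f\|\le C_0\omega,\qquad \|f-f(\cdot-z)\|\le C_0\omega|z|/r .
\end{equation}

\medskip\noindent\emph{Beurling's estimate.} Let $U$ be lattice-connected with diameter at least $r$. A simple random walk started within distance $d\ge1$ of $U$ travels distance $r$ before hitting $U$ with probability at most $C_0(d/r)^{1/2}$.

\medskip\noindent\emph{Monotonicity} \cite{Pre}. The law of a GFF conditioned on $\phi(u)\in I_u$ for all $u$, where the $I_u$ are intervals, is stochastically increasing in their endpoints and in the boundary values.

\medskip
The inequality in \eqref{CM} loses a power of the probability, which is too much for arm events. The next lemma loses only a constant.

\begin{lemma}\label{compare}
Let $\phi$ be the GFF on $B(x,r)$, and let $E$ depend only on the values in $B(x,r/2)$.
\begin{enumerate}
\item[(i)] For every $t$, $\ \PP(\phi-t\in E)\le C_0\int_{\mathbb R}\PP(\phi-s\in E)\,ds$.
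\item[(ii)] If $\Phi$ is the GFF on a box of radius at most $Lr$ containing $B(x,r)$, then $\PP(\phi\in E)\le C_L\PP(\Phi\in E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be a centred random function, independent of $\phi$. The equality in \eqref{CM} and Jensen's inequality in $f$ give $\PP(\phi+f\in E)\ge e^{-\E\|f\|^2/2}\PP(\phi\in E)$. Let $\chi$ be a cutoff equal to $1$ on $B(x,r/2)$ and supported in $B(x,3r/4)$. For (i), take $f=s\chi$ with $s$ uniform on $[-1,1]$. For (ii), take $f=\chi H$, where $\Phi=\phi+H$ on $B(x,r)$.
\end{proof}

Circuits are supplied by the comparison of the field with local times.

\begin{theorem}[\textbf{Lupu \cite{Lup}, Zhai \cite[Theorem 3.1]{Zha}}]
On a finite network, let $\phi$ be the GFF pinned at $v_0$. Let $L$ be the local time field, normalized by the total conductances at the vertices, of the continuous-time walk started at $v_0$ and stopped when $L(v_0)=K^2/2$. Then $(\phi+K)_+$ stochastically dominates $\sqrt{2L}$.
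\end{theorem}

\begin{corollary}\label{circ}
Consider an annulus whose inner radius, width and distance to the boundary are at least a fixed fraction of the size of the box. With probability at least $1-Ce^{-cK^2}$, it contains a lattice circuit on which $\phi\ge-K$ and a lattice circuit on which $\phi\le K$.
\end{corollary}

\begin{proof}
Identify the boundary to one vertex $v_0$. The excursions from $v_0$ that reach the middle of the annulus arrive, in local time, at a rate bounded below. Each of them makes a circuit in the annulus with probability bounded below. So the range of the walk contains a circuit with probability at least $1-e^{-cK^2}$. Apply the theorem to $\phi$ and to $-\phi$.
\end{proof}

The last lemma of this section is a variant of the expectation bounds in \cite[Section 3]{SS}.

\begin{lemma}\label{repel}
Let $K\ge1$ and $\eta=c/K$, for a small absolute constant $c$. Condition the GFF on a family of one-sided inequalities, at most one at each interior vertex, with thresholds in $[-K-1,K+1]$. If the inequality at $v$ is $\phi(v)\ge t$, then the conditional mean of $\phi(v)$ is at least $t+\eta$. If it is $\phi(v)\le t$, then the conditional mean is at most $t-\eta$.
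\end{lemma}

\begin{proof}
By symmetry it is enough to treat the first case. By monotonicity we may replace all the other inequalities by the event $E$ that $\phi(u)\le-K-1$ at every interior vertex $u\ne v$. The density $g$ of $\phi(v)$ given $E$ satisfies
\[
(\log g)'(\tau)=\sum_{u\sim v}\big(\E[\phi(u)\mid E,\phi(v)=\tau]-\tau\big).
\]
Let $\mathfrak a$ be the potential kernel of $\Z^2$, and put $f(u):=L(K+1+\mathfrak a(u-v))$ with $L\ge1$. This function is harmonic off $v$. For $\tau\ge-K-1$, the conditional means above can only decrease if we lower the values at $v$ and on the boundary to those of $-f$. The field then becomes $\psi-f$, where $\psi$ is a centred GFF pinned at $v$ and on the boundary. We have $\operatorname{Var}\psi(u)\le C_0\mathfrak a(u-v)$, and $\mathfrak a(z)$ is of order $\log(1+|z|)$. Hence, for a large absolute $L$, a union bound gives $\PP(\psi-f\in E)\ge1/2$. For $u\sim v$ the conditional mean is therefore at least $-f(u)-2\E|\psi(u)|\ge-C_0K$.

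It follows that $(\log g)'\ge-C_0K$ on $[t,t+2]$. With $\lambda:=1/(C_0K)\le1$, we get $g(\tau+\lambda)\ge g(\tau)/e$ for $\tau\in[t,t+\lambda]$. So $\phi(v)\ge t+\lambda$ has conditional probability at least $1/4$.
\end{proof}

\section{Saddles and taut paths}\label{saddles}

Almost surely the field takes distinct values at the interior vertices, and we assume this throughout.

\begin{definition}
A vertex $y$ is an $R$-saddle of $\phi$ if two distinct clusters of $\{\phi<\phi(y)\}\cap B(y,R)$ are both adjacent to $y$ and both meet $\partial B(y,R)$.
\end{definition}

\subsection{The number of saddles}\label{count}

\begin{proposition}\label{sad}
Fix $M\ge8$. For the GFF on $B(MR)$, the number $\mathcal N$ of $R$-saddles in $B(MR/2)$ satisfies $\E\mathcal N^2\le C_M$, uniformly in $R$.
\end{proposition}

\begin{proof}
We may suppose that $R$ is large. Put $s:=\lfloor R/20\rfloor$. By a covering, it is enough to bound the number of $R$-saddles in one box $B(x,s)$. We again call this number $\mathcal N$, and take $x$ as the origin. Fix an integer $K\ge1$, and let $\eta$ be as in Lemma \ref{repel}.

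\smallskip\noindent\emph{Step 1: saddles give alternating crossings.} Call a cluster of $\{\phi\le t\}\cap B(4s)$ \emph{long} if it meets both $B(s+1)$ and $\partial B(4s)$. As $t$ increases, the number of long clusters drops at the value of each saddle in $B(s)$. It rises only when a long cluster is born, meaning that it contains no earlier long cluster, and then it rises by one. So there are more than $\mathcal N$ births. Let $\mathcal C_i$ be the clusters at birth and $a_i$ the corresponding levels. For $i\ne j$, the sets $\mathcal C_i$ and $\mathcal C_j$ lie in different clusters of $\{\phi\le a_i\vee a_j\}\cap B(4s)$.

Suppose that $B(4s)\setminus B(2s)$ contains the two circuits of Corollary \ref{circ}. Every long cluster meets both, so $a_i\in[-K,K]$ for all $i$ but possibly one. Each $\mathcal C_i$ contains a path between the long sides of $[-4s,4s]\times[2s,4s]$ or of one of its three rotations. Cover $[-K,K]$ by $O(K^2)$ intervals $[t,t+\eta]$ with $|t|\le K$. For one of these intervals and one rectangle, say the first, we obtain $k\ge c\mathcal N/K^2$ such paths whose birth levels lie in $[t,t+\eta]$. By duality, any two consecutive ones are separated by a top-to-bottom lattice path in $\{\phi\ge t\}$. We thus have $2k-2$ disjoint crossings, ordered from left to right, which lie alternately in $\{\phi\ge t\}$ and in $\{\phi\le t+\eta\}$.

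\smallskip\noindent\emph{Step 2: an exploration.} Fix $t$. Let $\mathcal R:=[-5s,8s]\times[2s,4s]$, and let $U_0$ be its left side. The test at stage $i\ge1$ is $\phi\ge t$ for odd $i$, and $\phi\le t+\eta$ for even $i$. At stage $i$ we test every vertex of $\mathcal R\setminus U_{i-1}$ that is a lattice neighbour of $U_{i-1}$, or of a vertex that has failed the test at this stage. We continue until no such vertex is left, and add all tested vertices to $U_{i-1}$ to form $U_i$.

The set $U_i$ is lattice-connected. Its \emph{front}, the set of its vertices with a lattice neighbour in $\mathcal R\setminus U_i$, consists of vertices that passed the test at stage $i$. Call stage $i$ \emph{successful} if $U_i\subseteq[-5s,4s]\times[2s,4s]$. In the situation of Step 1, induction shows that $U_i$ stays on or to the left of the $i$-th crossing. So the first $2k-2$ stages are successful.

Let $\G_i$ be generated by the outcomes of the tests up to stage $i$, and put $m_i:=\E[\phi\mid\G_i]$. This function is harmonic off $U_i$. No vertex is tested twice, so Lemma \ref{repel} shows that on the front
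\begin{equation}\label{front}
m_i\ge t+\eta\quad\text{for odd }i,\qquad m_i\le t\quad\text{for even }i .
\end{equation}

\smallskip\noindent\emph{Step 3: moving away from the front.} For a power of two $d\le s$ and $z\in d\Z^2\cap B(10s)$, let $H_{z,d}$ be the harmonic extension of $\phi$ from $\partial B(z,2d)$. Define
\[
\Xi:=\max\Big\{s^{-1/2}\max_{\mathcal R}|\phi|,\ \max_{d,z}\,(d/s)^{1/2}\max_{B(z,d)}|H_{z,d}|\Big\}.
\]
For $p\ge6$ we have $\E\,\Xi^p\le C_p\sum_d(s/d)^{2-p/2}(1+\log(s/d))^{p/2}\le C_p$. If $B(z,2d)$ misses $U_i$, then $m_i=\E[H_{z,d}\mid\G_i]$ on this box.

Assume that $\E[\Xi\mid\G_i]\le K$ for every $i$. Then, for $v\in\mathcal R$ and $0<d\le s$,
\begin{equation}\label{growth}
|m_i(v)|\le CK(s/d)^{1/2}\qquad\text{whenever }\operatorname{dist}(v,U_i)\ge d .
\end{equation}
Let $\rho:=c'K^{-4}$, with $c'$ small. If $\rho s<1$ then $\mathcal N\le CK^8$, so suppose that $\rho s\ge1$. Place points with spacing $u:=\lceil\rho s\rceil$ along $[-5s,6s]\times\{3s\}$, starting from its left end. For a successful stage $i$, let $o_i$ be the rightmost of these points within distance $2u$ of $U_i$. Then $\operatorname{dist}(o_i,U_i)>u$, and $o_i$ moves to the right as $i$ increases. We claim that
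\begin{equation}\label{obs}
m_i(o_i)\ge t+3\eta/4\quad\text{for odd }i,\qquad m_i(o_i)\le t+\eta/4\quad\text{for even }i .
\end{equation}

Take $i$ odd, the other case being symmetric. Put $w:=(t+\eta-m_i)_+$ on $\mathcal R\setminus U_i$ and $w:=0$ on $U_i$. The box $B(o_i,s/2)$ misses the top, bottom and right sides of $\mathcal R$. By \eqref{front}, $w$ is subharmonic at the vertices of this box that lie in $\mathcal R\setminus U_i$. Let $S(r)$ be the maximum of $w$ on $B(o_i,r)\cap\mathcal R$. At vertices with distance at least $d$ from $U_i$ we use \eqref{growth}, and at the other vertices we use Beurling's estimate. For a large absolute $L$, this gives
\[
S(r)\le\max\big\{CK(s/d)^{1/2},\ S(r+Ld)/4\big\}\qquad\text{if }r+Ld\le s/2,
\]
and the second term can be omitted when $d\le1$. Iterating with $d=2^{-j}s/(4L)$, $j\ge1$, yields $S(s/4)\le CK$. A further application of Beurling's estimate gives $w(o_i)\le CK\rho^{1/2}\le\eta/4$, which is \eqref{obs}.

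\smallskip\noindent\emph{Step 4: counting the stages.} For each of the $O(1/\rho)$ points $o$, let $X_o$ be the value at $o$ of the harmonic extension of $\phi$ from $\partial B(o,u)$. Let $V_o$ be the quadratic variation of the martingale $\E[X_o\mid\G_i]$. By Burkholder's inequality, $\|V_o\|_{L^4}\le C\log(1/\rho)$. The martingale equals $m_i(o)$ when $o_i=o$. So if stages $i$ and $i+1$ are successful and $o_i=o_{i+1}=o$, it moves by at least $\eta/2$. The number of successful stages is therefore at most $C/\rho+4\eta^{-2}\sum_oV_o$.

Let $G_K$ be the event that the circuits of Step 1 exist and that $\sup_i\E[\Xi\mid\G_i]\le K$ in each of the $O(K^2)$ explorations. We have shown that $\|\mathcal N\one_{G_K}\|_{L^4}\le CK^{C_0}$. By Corollary \ref{circ} and Doob's inequality, $\PP(G_K^c)$ decays faster than every power of $K$, uniformly in $R$. Splitting according to the least $K$ for which $G_K$ occurs, with $G_0:=\emptyset$, we obtain
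\[
\E\mathcal N^2\le C\sum_{K\ge1}K^{2C_0}\PP(G_{K-1}^c)^{1/2}\le C.\qedhere
\]
\end{proof}

Averaging over translations turns this count into an estimate for one vertex.

\begin{corollary}\label{point}
Fix $M\ge8$. Let $\psi$ be the GFF on $B(MR)$, and let $H$ be a deterministic harmonic function on $B(4R)$ with oscillation $\omega$. For every $y\in B(R)$,
\[
\PP(y\text{ is an $R$-saddle of }\psi+H)\le C_MR^{-2}e^{C_0\omega^2}.
\]
\end{corollary}

\begin{proof}
The event depends only on the differences of the field in $B(2R)$, so we may replace $H$ by the function $f$ of \eqref{cutoff}. Let $\Phi$ be the GFF on $B((M+1)R)$, and put $f_z:=f(\cdot-z)$ for $z\in B(R)$. By translation, Lemma \ref{compare}(ii) and \eqref{CM}, the probability is at most
\[
C\,\E\big[\one\{y+z\text{ is an $R$-saddle of }\Phi\}\,e^{X}\big],\qquad X:=\max_{z'\in B(R)}\langle\Phi,f_{z'}\rangle .
\]
By \eqref{cutoff}, Dudley's bound and Gaussian concentration, $\E e^{2X}\le C_0e^{C_0\omega^2}$. Average over $z$, and apply the Cauchy--Schwarz inequality and Proposition \ref{sad}.
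\end{proof}

\subsection{Taut paths}

The circuit used for the upper bound will have the following property locally.

\begin{definition}
A self-avoiding path $\gamma$ in a box $B$ is taut in $B$ if, for every subpath $\sigma$ of $\gamma$, every path in $B$ with the same endpoints as $\sigma$ contains a vertex where $\phi\ge\max_\sigma\phi$.
\end{definition}

Let $Z_\eps(x,r;t)$ be the event that some path, taut in $B(x,8r)$ and with both ends on $\partial B(x,8r)$, lies in $\{\phi\le t+\eps\}$ and contains a vertex $y\in B(x,r)$ with $\phi(y)\ge t$.

\begin{lemma}\label{zip}
Let $M$ be a sufficiently large power of two. For the GFF on $B(Mr)$, where $r$ is a power of two, $\PP(Z_\eps(0,r;t))\le C_M\eps$ for every $t\in\mathbb R$ and $\eps>0$.
\end{lemma}

\begin{proof}
Let $p(r)$ be the supremum of this probability over $t$. If $r\le4M$, then $p(r)\le C\eps$, because one of a bounded number of vertices must have its value in $[t,t+\eps]$. Otherwise put $r':=r/(4M)$.

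Suppose that the event occurs, with path $\gamma$ and vertex $y_0$. Given $y_k\in B(3r)$, follow $\gamma$ from $y_k$ in both directions until it first reaches $\partial B(y_k,r')$. Let $y_{k+1}$ be the highest vertex of this subpath. If $y_{k+1}=y_k$, then tautness makes $y_k$ an $r'$-saddle, and its value is in $[t,t+\eps]$. By Lemma \ref{compare}(i), Fubini's theorem and Proposition \ref{sad}, such a saddle exists in $B(3r)$ with probability at most $C\eps$.

If there is no such saddle, the values $\phi(y_k)$ increase strictly until $y_k$ leaves $B(3r)$. Let $x_1$ and $x_2$ be points of $r'\Z^2$ nearest to $y_0$ and to this last $y_k$. Then $x_1,x_2\in B(4r)$, $|x_1-x_2|\ge r$, and both events $Z_\eps(x_i,r';t)$ occur.

For fixed $x_1,x_2$, condition on the field outside the interiors of the disjoint boxes $B(x_i,Mr')$. The two events become independent. By \eqref{cutoff} and \eqref{CM}, the $i$-th has conditional probability at most $p(r')^{3/4}\exp(C_0Y_i^2/M^2)$, where $Y_i$ is the oscillation of the harmonic part on $B(x_i,Mr'/2)$. For large $M$, the product of the two exponentials has bounded mean. Summing over the boundedly many pairs $x_1,x_2$ gives
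\[
p(r)\le C\eps+Cp(r')^{3/2}.
\]
For small $\eps$, induction yields $p(r)\le2C\eps$ for every $r$. For the remaining $\eps$ the claim is trivial.
\end{proof}

\section{Four-arm estimates}\label{armsec}

We prove Theorem \ref{arms} in a conditional form, so that it can be multiplied over nested annuli at a constant cost for each.

\subsection{Scales and weights}

Fix $\kappa\in(0,1/4]$. We choose first a small $\theta>0$ and then a large power of two $\Lambda$, both depending only on $\kappa$. Given a centre $x$, write $B_j:=B(x,\Lambda^j)$ and $A(a,b):=B_b\setminus B_a$. All indices are positive integers, and all boxes are assumed to lie in $B(N)$. Let $\F_j$ be generated by the field on and outside $\partial B_j$. Let $Y_j$ be the oscillation on $B(x,\Lambda^j/2)$ of the harmonic extension of $\phi$ from $\partial B_j$, and set
\[
W_j:=\exp(\theta Y_j^2).
\]
For $a<b$, the Markov property gives $Y_a\le C_0\Lambda^{a-b}Y_b+Y'$, where $Y'$ is independent of $\F_b$ and has a uniformly Gaussian tail. Thus, if $\theta$ is small and $\Lambda$ is large, then $\E W_j\le C$ and
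\begin{equation}\label{W}
\E[W_a\mid\F_b]\le\E[W_a^{1/\kappa}\mid\F_b]^{\kappa}\le C\exp\big(C_0\theta\Lambda^{2(a-b)}Y_b^2\big)\le CW_b^{1/4}.
\end{equation}

Choose functions $0\le\chi_j\le1$, with $\|\chi_j\|$ bounded above and below, that equal $1$ on the annulus $\{2\Lambda^j\le|v-x|\le3\Lambda^j\}$ and are supported in $\{\frac32\Lambda^j<|v-x|<\frac72\Lambda^j\}$. Define
\[
z_j:=\langle\phi,\chi_j\rangle/\|\chi_j\|^2,\qquad
\ell_j^-:=\max_\Gamma\min_{v\in\Gamma}\phi(v),\qquad \ell_j^+:=\min_\Gamma\max_{v\in\Gamma}\phi(v),
\]
where $\Gamma$ runs over the lattice circuits in the first of these annuli. Call the scale $j$ \emph{$K$-good} if
\[
Y_j\le K,\qquad|z_j|\le K,\qquad \ell_j^+-\ell_j^-<K,
\]
and \emph{$K$-bad} otherwise. This event belongs to $\F_j$ and depends only on the differences of $\phi$ in $B(x,4\Lambda^j)$.

\begin{lemma}\label{bad}
For every $q>0$ there exists $K$ such that $\E[W_j\one\{j\text{ is $K$-bad}\}\mid\F_{j+1}]\le qW_{j+1}$ for every $j$.
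\end{lemma}

\begin{proof}
By \eqref{W}, the left-hand side is at most $CW_{j+1}^{1/4}\PP(j\text{ is $K$-bad}\mid\F_{j+1})^{1/2}$. This is at most $qW_{j+1}$ if $Y_{j+1}$ exceeds a constant depending on $q$. If it does not, the conditional probability tends to $0$ uniformly as $K\to\infty$, by the Markov property and Corollary \ref{circ}.
\end{proof}

Let $F_\eps(a,b;t)$ be the event that $A(a,b)$ has two crossings in $\{\phi<t\}$ which are not connected in $A(a,b)\cap\{\phi<t+\eps\}$. For $a=b$ it is the sure event. This event belongs to $\F_a$, and it implies the same event for every smaller concentric annulus. Every crossing meets every lattice circuit, so
\begin{equation}\label{window}
\text{on }F_\eps(a,b;t),\qquad \ell_j^-<t\le\ell_j^+\quad\text{for }a\le j<b .
\end{equation}

\subsection{Proof of Theorem \ref{arms}}

We begin with the case $\eps=0$.

\begin{proposition}\label{four}
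For $a<b$ and $t\in\mathbb R$,
\[
\E\big[\one_{F_0(a,b-1;t)}W_a\mid\F_b\big]\le C\Lambda^{-2(b-a)}W_b .
\]
\end{proposition}

\begin{proof}
Let $a\le b-2$ and $R:=\Lambda^{b-1}/4$. Let $\mathcal N(\phi)$ be the number of $R$-saddles of $\phi$ in $B(x,4\Lambda^a)$. We claim that if $a$ is $K$-good, then
\begin{equation}\label{coarea}
\int_{\mathbb R}\one_{F_0(a,b-1;t)}\,dt\le\int_{-K}^K\mathcal N(\phi+s\chi_a)\,ds .
\end{equation}

Take $t$ for which the event holds. Let $\sigma_1,\sigma_2$ be the parts of the two crossings between their last visits to $B(x,4\Lambda^a)$ and $\partial B_{b-1}$. We ask whether they are connected in $B_{b-1}\cap\{\phi+s\chi_a<t\}$. By \eqref{window}, for $s=-K$ this set contains a lattice circuit at scale $a$, as well as both crossings, so they are connected. For $s=K$ its complement contains such a circuit. A connection would then lie in $A(a,b-1)\cap\{\phi<t\}$, so there is none.

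Let $s\in[-K,K]$ be the value at which the connection disappears. For all but finitely many $t$, only one vertex $y$ satisfies $\phi(y)+s\chi_a(y)=t$, since two distinct lines meet at most once. This vertex lies in the support of $\chi_a$ and is adjacent to the distinct clusters of $\sigma_1$ and $\sigma_2$. Hence it is an $R$-saddle of $\phi+s\chi_a$. Each map $s\mapsto\phi(y)+s\chi_a(y)$ is $1$-Lipschitz, and \eqref{coarea} follows.

Now condition on $\F_b$. Goodness is unaffected by adding a constant to the field, so Lemma \ref{compare}(i) and \eqref{coarea} give
\begin{align*}
\PP(F_0(a,b-1;t),\ a\text{ is $K$-good}\mid\F_b)
&\le C\int_{-K}^K\E\big[\mathcal N(\phi+s\chi_a)\one\{|z_a|\le K\}\mid\F_b\big]\,ds\\
&\le C_K\,\E[\mathcal N(\phi)\mid\F_b]\le C_K\Lambda^{-2(b-a)}W_b .
\end{align*}
The second inequality holds because the Cameron--Martin density is bounded on $\{|z_a|\le2K\}$. The third is Corollary \ref{point}, with $\omega\le C_0Y_b/\Lambda$ and $\Lambda$ large.

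Denote the conditional expectation in the statement by $p(a)$, and take $K$ from Lemma \ref{bad} with $q=\Lambda^{-2}/2$. Splitting according to whether $a$ is good gives
\[
p(a)\le C\Lambda^{-2(b-a)}W_b+\tfrac12\Lambda^{-2}p(a+1).
\]
Since $p(b-1)\le CW_b$ by \eqref{W}, downward induction on $a$ finishes the proof.
\end{proof}

A gap between the two levels leaves room to perturb the field independently at every scale. This is the source of the extra decay.

\begin{proposition}\label{gap}
For $a<b$, $t\in\mathbb R$ and $\eps\in[0,1]$,
\[
\PP(F_\eps(a,b-1;t)\mid\F_b)\le C\big(\Lambda^{-2}e^{-c\eps}\big)^{b-a}W_b .
\]
\end{proposition}

\begin{proof}
Condition on $\F_b$, and consider the $d:=b-a-1$ scales $j\in[a,b-2]$. By \eqref{W} and Lemma \ref{bad}, the probability that more than half of them are $K$-bad is at most $(2C)^dq^{d/2}W_b$. We fix $q$, and then $K$, so that this is at most $\Lambda^{-3d}W_b$.

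The functions $\chi_j$ are orthogonal. So the $z_j$ are independent centred Gaussian variables, with variances bounded above and below, and they are independent of $\phi^\perp:=\phi-\sum_jz_j\chi_j$. Fix $\phi^\perp$, and let $E,E'\subseteq\mathbb R^d$ be the sections of $F_\eps(a,b-1;t)$ and $F_0(a,b-1;t+\eps)$. Adding a function with values in $[0,\eps]$ maps the first event into the second, so $E+[0,\eps]^d\subseteq E'$.

By \eqref{window}, $E\subseteq\prod_jI_j$, where $I_j$ is the interval of values of $z_j$ for which $\ell_j^-<t\le\ell_j^+$. It depends only on $\phi^\perp$. Let $J$ be the set of $j$ with $I_j\subseteq[-2K,2K]$. On $F_\eps(a,b-1;t)$, every good scale belongs to $J$.

If $G\subseteq[-2K,2K]$ is a non-empty Borel set, then $G+[0,\eps]$ contains both $G$ and $(\sup G,\sup G+\eps)$. Its measure under the law of $z_j$ is therefore at least $1+c\eps$ times that of $G$. Enlarge $E$ in the directions $j\in J$, one at a time. By Fubini's theorem, the measure of $E'$ is at least $(1+c\eps)^{|J|}$ times that of $E$. Hence
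\[
\PP(F_\eps(a,b-1;t)\mid\F_b)\le(1+c\eps)^{-d/2}\,\PP(F_0(a,b-1;t+\eps)\mid\F_b)+\Lambda^{-3d}W_b ,
\]
and Proposition \ref{four} applies.
\end{proof}

For Theorem \ref{arms}, take $\kappa=1/4$, the least $a\ge1$ with $\Lambda^a\ge r$ and the greatest $b$ with $\Lambda^b\le R$. The claim is trivial unless $a<b$, and then it follows by taking expectations in Proposition \ref{gap}.

\section{Proof of Theorem \ref{main}}\label{mainsec}

Let $\A$ be the annulus between $\partial B(\alpha N)$ and $\partial B(\beta N)$, boundaries included, and define $\A'$ in the same way with $\alpha',\beta'$. Let $n$ be the greatest integer with $\Lambda^n\le\rho N$, where $\rho>0$ is small compared with the distances between $0,\alpha',\alpha,\beta,\beta',1$. Thus $n$ is of order $\log N$.

\subsection{The lower bound}

Here we take $\kappa=1/4$ and $\eps:=\sqrt{(\log n)/n}$. A \emph{moat} of a set $S\subseteq\A$ is a triple $(z,a,b)$, with $z\in\Z^2$ and $a<b\le n$, such that
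\[
\emptyset\ne S\cap B(z,3\Lambda^b)\subseteq B(z,\Lambda^a).
\]
It \emph{encloses} the points of $S\cap B(z,\Lambda^a)$. It is \emph{blocked at level $t$} if $F_\eps(a,b;t)$ occurs with centre $z$.

\begin{lemma}\label{bypass}
Let $\gamma$ be a closed path in $\A'$ with non-zero winding number, and suppose that $S:=\gamma\cap\{\phi\ge t\}$ lies in $\A$. Then there is a closed path $\gamma'$ in $\A'$, with the same winding number, such that $S':=\gamma'\cap\{\phi\ge t+\eps\}$ is contained in $S$, and every moat of $S$ enclosing a point of $S'$ is blocked at level $t$.
\end{lemma}

\begin{proof}
Go through the unblocked moats in decreasing order of $b$. Keep a moat if its box $B(z,\Lambda^b)$ is disjoint from the boxes already kept. The box of a discarded moat lies in $B(z,3\Lambda^b)$ for some kept moat $(z,a,b)$. So every point enclosed by an unblocked moat is enclosed by a kept one.

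For each kept moat, consider the maximal subpaths of $\gamma$ in $B(z,\Lambda^b)$ that meet $B(z,\Lambda^a)$. Each begins and ends with a crossing, in $\{\phi<t\}$, of the annulus between these boxes. As the moat is not blocked, the subpath can be replaced by a path in this annulus with the same endpoints, on which $\phi<t+\eps$. The replacements take place in disjoint boxes inside $\A'$, so they preserve the winding number. They remove all the enclosed points.
\end{proof}

For $X\subseteq\Z^2$, let $\nu_j(X)$ be the largest size of a $\Lambda^j$-separated subset of $X$, that is, one whose points are at mutual distances at least $\Lambda^j$. The next lemma compares a set with the part of it that can survive Lemma \ref{bypass}.

\begin{lemma}\label{tree}
There exists $C_*$ such that the following holds with probability tending to one. Let $t\in(h+\eps\Z)\cap[h,h+1]$, $1\le u\le n$ and $\emptyset\ne X\subseteq S\subseteq\A$. If every moat of $S$ enclosing a point of $X$ is blocked at level $t$, then
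\begin{equation}\label{treeineq}
\sum_{j=u+2}^n\nu_j(X)\le C_*\,\frac{\log n}{\eps}\,\nu_u(S).
\end{equation}
\end{lemma}

\begin{proof}
We extract from $(X,S)$ a family of disjoint annuli with four arms, and take a union bound over such families. Put $m:=\nu_u(S)$.

\smallskip\noindent\emph{Step 1: nets.} Let $X_u$ be a maximal $\Lambda^u$-separated subset of $X$. For $u<j\le n$, let $X_j$ be a maximal $\Lambda^j$-separated subset of $X_{j-1}$. For $x\in X_u$, let $e(x)$ be the greatest $j$ with $x\in X_j$. Every point of $X$ is within $2\Lambda^j$ of $X_j$, so $|X_j|\ge\nu_{j+1}(X)$. Hence the left-hand side of \eqref{treeineq} is at most
\[
L:=\sum_{j=u+1}^n|X_j|=\sum_{x\in X_u}(e(x)-u).
\]

Call a pair $(x,j)$, with $u\le j\le e(x)-2$, \emph{occupied} if some $v_x\in S$ satisfies $\Lambda^j<|v_x-x|\le\Lambda^{j+1}$. There are at most $3m$ occupied pairs; this is a form of the linear bound for well-separated pairs in \cite{CK}. To see it, fix $j$ and start from a largest $\Lambda^{j+3}$-separated subset of $S$. For each occupied $(x,j)$, delete the point of this subset, if there is one, at distance less than $\Lambda^j$ from $\{x,v_x\}$. Then add all the points $x$ and $v_x$. The points $x$ are $\Lambda^{j+2}$-separated, so the resulting set is $\Lambda^j$-separated. Thus at most $\nu_j(S)-\nu_{j+3}(S)$ pairs are occupied at scale $j$, and these bounds sum to at most $3m$.

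\smallskip\noindent\emph{Step 2: annuli.} For each $x\in X_u$, divide its unoccupied scales in $[u,e(x)-2]$ into maximal runs $\{a,\dots,b-1\}$. There are at most $4m$ runs in total. For each run, $S$ has no point $v$ with $\Lambda^a<|v-x|\le\Lambda^b$. Let $\hat x$ be a point of $\Lambda^u\Z^2$ nearest to $x$, and put $g:=\lceil\log n\rceil$. Retain the runs with $b-a\ge g+5$. For such a run, $(\hat x,a+1,b-g-2)$ is a moat of $S$ enclosing $x$, so it is blocked. Moreover,
\begin{equation}\label{total}
\sum_{\text{retained runs}}(b-a-g-2)\ge L-Cm\log n .
\end{equation}

The \emph{shells} $\{\Lambda^{a+1}\le|v-\hat x|\le\Lambda^{b-1}\}$ of the retained runs are pairwise disjoint. This is clear for two runs with the same $x$. For runs $(x,a,b)$ and $(x',a',b')$ with $x\ne x'$ and $b'\le b$, we have $|x-x'|\ge\Lambda^{e(x)\wedge e(x')}\ge\Lambda^{b'}$. If $|x-x'|>\Lambda^b$, the shells are far apart. Otherwise $|x-x'|\le\Lambda^a$, so $b'\le a$ and the second shell lies in the hole of the first.

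\smallskip\noindent\emph{Step 3: the union bound.} With probability tending to one, $\max|\phi|\le Cn$, and we work on this event. Fix a deterministic family of runs with disjoint shells that satisfies \eqref{total}. For each run, consider the event that its moat is blocked and that $Y_{b-1}\le2Cn$, with centre $\hat x$. This event depends only on the field in the shell. Apply Proposition \ref{gap} with outer scale $b-g-1$, and then \eqref{W}, noting that $\Lambda^g\ge n$. The conditional probability of the event given $\F_{b-1}$ is at most $C(\Lambda^{-2}e^{-c\eps})^{b-a-g-2}$.

Order the shells by decreasing outer radius. Every earlier shell then lies outside the box bounded by a later one, so these estimates multiply. By \eqref{total}, all the events occur with probability at most $n^{Cm}\Lambda^{-2L}e^{-c\eps L}$.

It remains to count the families for given $u,m,L$. If $e(x)<n$, choose a parent of $x$ in $X_{e(x)+1}$ within distance $\Lambda^{e(x)+1}$. This defines a forest on at most $m$ vertices. There are at most $n^{Cm}$ choices for its shape and for the labels $e(x)$. The same bound holds for the choice of the occupied pairs, since at most $3m$ are chosen from at most $mn$. Given the rounded position of its parent, there are at most $C\Lambda^{2(e(x)-u)}$ choices for $\hat x$. This is also true for a root, as $N\le C\Lambda^n$. So there are at most $n^{Cm}\Lambda^{2L}$ families.

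For $C_*$ large, the sum of $n^{Cm}e^{-c\eps L}$ over $L>C_*m\eps^{-1}\log n$ is at most $n^{-3m}$. The sum of this bound over $m\ge1$, $u$ and $t$ tends to zero.
\end{proof}

\begin{proof}[Proof of \eqref{lower}]
Let $\delta\in(0,1)$. Subtracting $\delta$ from the field on $\A'$ changes its law there by at most $C\delta$ in total variation. Hence, given $D_N(\alpha',\beta';h)\ge1$, there is a lattice crossing of $\A'$ in $\{\phi\ge h+\delta\}$ with probability at least $1-C\delta$. Choose $\delta$ with $C\delta<p$, and suppose that this crossing exists and that the conclusion of Lemma \ref{tree} holds.

By Menger's theorem and duality, $\A$ contains a closed path $\gamma_0$ with non-zero winding number for which $S_0:=\gamma_0\cap\{\phi\ge h\}$ has at most $D_N(\alpha,\beta;h)$ points. Put
\[
d:=\lceil2C_*\eps^{-1}\log n\rceil+1,\qquad k:=\big\lfloor\min\{\delta/\eps,\,(n-1)/d\}\big\rfloor\ge c\sqrt{n/\log n}.
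\]
Apply Lemma \ref{bypass} successively at the levels $h+i\eps$, $0\le i<k$. We obtain closed paths $\gamma_i$ and decreasing sets $S_i:=\gamma_i\cap\{\phi\ge h+i\eps\}$. The path $\gamma_k$ meets the crossing in $\{\phi\ge h+\delta\}$, so $S_k\ne\emptyset$. Since $\nu_j$ decreases in $j$, \eqref{treeineq} gives $\nu_u(S_i)\ge2\nu_{u+d}(S_{i+1})$ whenever $u+d\le n$. Therefore
\[
D_N(\alpha,\beta;h)\ge\nu_1(S_0)\ge2^k\nu_{1+kd}(S_k)\ge2^k.\qedhere
\]
\end{proof}

\subsection{The upper bound}

Now let $\kappa\in(0,1/4]$ be arbitrary, and put $\eps:=n^{-1/2}$. Fix $h'>h$. For $x\in\A$, let $T(x)$ be the event that $\phi(x)\ge h$ and that $x$ lies on a path in $\{\phi\le h'\}$ which is taut in $B_n=B(x,\Lambda^n)$ and has both ends on $\partial B_n$.

\begin{proposition}\label{onepoint}
For $x\in\A$, $\ \PP(T(x))\le\Lambda^{-2n}\exp(Cn^{1/2+\kappa})$.
\end{proposition}

\begin{proof}
For $2\le j\le n-2$, put $r:=\Lambda^j/32$. Let $Z_j(t)$ be the union of the events $Z_\eps(z,r;t)$ over the boundedly many $z\in r\Z^2$ within distance $r$ of $A(j,j+1)$. This event belongs to $\F_{j-1}$ and depends only on the field in $B(x,2\Lambda^{j+1})$. For the GFF on $B_{j+2}$, it has probability at most $C\eps$, by Lemma \ref{compare}(ii) and Lemma \ref{zip} with $M=64\Lambda^2$. By \eqref{cutoff} and \eqref{CM}, and because $\Lambda$ is large,
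\[
\PP(Z_j(t)\mid\F_{j+2})\le C\eps^{1-\kappa}\exp\big(C_0\kappa^{-1}\Lambda^{-2}Y_{j+2}^2\big)\le C\eps^{1-\kappa}W_{j+2}^{1/2}.
\]
H\"older's inequality and \eqref{W} then give
\begin{equation}\label{Zj}
\E\big[\one_{Z_j(t)}W_{j-1}\mid\F_{j+2}\big]\le C\eps^{1-2\kappa}W_{j+2}.
\end{equation}

Suppose that $T(x)$ occurs, with path $\gamma$. For $1\le j\le n$, let $t_j$ be the greatest element of $h+\eps\Z$ not exceeding $\max_{\gamma\cap B_j}\phi$. This sequence is non-decreasing and takes values in $[h,h']$. So there are at most $n^{C/\eps}$ possible sequences, and $J_1:=\{j:t_{j+2}\ne t_j\}$ has at most $C/\eps$ elements.

Call $j\in[2,n-2]\setminus J_1$ \emph{marked} if $\gamma$ has a vertex in $A(j,j+1)$ where $\phi\ge t_j$. For marked $j$ we have $\phi<t_j+\eps$ on $\gamma\cap B_{j+2}$, so $Z_j(t_j)$ occurs. Let $J_2$ be a maximal set of marked scales with mutual distances at least $3$, and put $J:=J_1\cup J_2\cup\{1,n\}$.

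Let $j<j'$ be consecutive elements of $J$ with $j'-j\ge7$, and put $a:=j+3$ and $b:=j'-3$. No scale in $[a,b]$ is marked or belongs to $J_1$. Hence $t_a=t_b$, and $\phi<t_a$ on $\gamma\cap A(a,b)$. On the other hand, $\gamma$ has a vertex $y\in B_a$ with $\phi(y)\ge t_a$. Each of the two halves into which $y$ divides $\gamma$ contains a crossing of $A(a,b)$. By tautness, these crossings are not connected in $A(a,b)\cap\{\phi<t_a\}$. So $F_0(a,b;t_a)$ occurs.

Fix the sequence $(t_j)$ and the set $J_2$. We estimate the intersection of all these events by conditioning successively, from the smallest scale to the largest. We use Proposition \ref{four} on each range $[j+3,j'-2]$, \eqref{Zj} on $[j-1,j+2]$ for $j\in J_2$, and \eqref{W} between these ranges. The ranges have disjoint interiors, and those of the first kind have total length at least $n-7|J|$. As $\E W_n\le C$, the probability of the intersection is at most
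\[
C^{|J|}\Lambda^{-2n}\eps^{(1-2\kappa)|J_2|}.
\]
Summing over $J_2$ and $(t_j)$ gives
\[
\PP(T(x))\le\Lambda^{-2n}\,n^{C/\eps}\,(1+C\eps^{1-2\kappa})^n\le\Lambda^{-2n}\exp(Cn^{1/2+\kappa}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{upper}]
Let $p>0$. Choose three concentric annuli $\A_1,\A_2,\A_3$ in $\A$, in this order, with widths and mutual distances of order $N$. By Corollary \ref{circ} there is $K>|h|$ such that, with probability at least $1-p$, each $\A_i$ contains a lattice circuit $\Gamma_i$, with $\phi\ge-K$ on $\Gamma_1\cup\Gamma_3$ and $\phi\le K$ on $\Gamma_2$. Take a deterministic $f\ge0$, vanishing on and outside $\partial B(N)$, with $f=3K$ on $\A_1\cup\A_3$, $f=0$ on $\A_2$ and $\|f\|\le CK$. Put $\phi':=\phi+f$.

Give the vertex of $\A$ with the $k$-th smallest value of $\phi'$ the weight $2^k$. Among the closed paths with non-zero winding number that lie strictly between $\Gamma_1$ and $\Gamma_3$, let $\gamma$ have the least total weight, counted with multiplicity. It is self-avoiding, since otherwise it splits into two lighter closed paths, one of which has non-zero winding number. Every vertex is heavier than all the lower vertices together, so comparison with $\Gamma_2$ shows that $\phi'\le K$ on $\gamma$.

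Let $x\in\gamma$, and follow $\gamma$ from $x$ in both directions up to $\partial B(x,\Lambda^n)$. This subpath is taut for $\phi'$ in $B(x,\Lambda^n)$. Indeed, suppose that a part of it could be replaced, within the box, by a path with a smaller maximum. We may take the new part to be self-avoiding, and it is then lighter than the old one. It avoids $\Gamma_1\cup\Gamma_3$, where $\phi'\ge2K$, and the replacement preserves the winding number. This contradicts the choice of $\gamma$.

Every lattice crossing of $\A$ in $\{\phi\ge h\}$ meets $\gamma$ at a vertex where $\phi'\ge h$. So $D_N(\alpha,\beta;h)$ is at most the number of $x\in\A$ for which $T(x)$ holds for the field $\phi'$, with $h'=K$. For the field $\phi$, Proposition \ref{onepoint} and Markov's inequality show that this number exceeds $\exp((\log N)^{1/2+2\kappa})$ with probability tending to zero. By \eqref{CM}, the same is true for $\phi'$. As $p$ and $\kappa$ are arbitrary, \eqref{upper} follows.
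\end{proof}

\end{document}
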